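\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hG}{\widehat{G}}

\title{Dense subsets and conjugacy classes in finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \( G \) be a nonabelian finite simple group, and let \( m(G) \) be the least index of a proper subgroup.
We show that if \( A \) is an arbitrary subset of density at least \( m(G)^{-c} \), then \( A^{-1}A \) meets every conjugacy class of \( G \)
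outside two explicit families of classes in classical groups. For the first family, which causes the failure of Pyber's conjecture on normal subsets,
we find the correct density. The second, made of transvections and some products of two transvections in symplectic and unitary groups, is left open.
We also prove an optimal form of Gowers' trick for two subsets of a classical group, and an analogue of the Frankl--R\"odl theorem for conjugacy classes.
\end{abstract}

\section{Introduction}

The product of three large subsets of a finite simple group is the whole group, by a well-known argument of Gowers~\cite{gowers}.
For two subsets this is false, and the natural substitute is the following problem. Given \( g \in G \), how large must \( A, B \subseteq G \) be
to guarantee that \( AB \) meets the conjugacy class \( g^G \)? For normal subsets this asks when \( g \in AB \).
For the product \( A^{-1}A \) it asks for the independence number of the Cayley graph \( \Cay(G, g^G) \).

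Skresanov~\cite{skresanov} showed that \( |A| \cdot |B| \geq R(g)^2 |G|^2 \) is sufficient, where
\[ R(g) = \max_{\chi \neq 1_G} |\chi(g)|/\chi(1) \]
and \( \chi \) ranges over irreducible characters. In groups of Lie type of bounded rank, \( R(g) \) is at most a fixed negative power of \( |G| \).
In unbounded rank the situation is different. If \( g \) has support \( t \) in a classical group over \( \F_q \),
then the bounds of Larsen and Tiep~\cite{larsenTiep} give \( R(g) \leq q^{-\sigma t} \), and this is the right order of magnitude.
So for fixed \( q \) and \( t \) the criterion applies only to sets of density above a fixed constant.

Part of this difficulty is real. Larsen, Shalev and Tiep~\cite{lst} found normal subsets of \( \mathrm{PSL}_n(q) \) of density bounded away from zero
whose product misses a nontrivial class. Pyber~\cite[20.74]{kourovka} asked whether, in a large simple group, a normal subset with \( A = A^{-1} \)
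and \( |A| > |G|/\log_2 |G| \) must satisfy \( A^2 = G \). The answer is positive for alternating groups~\cite{larsenTiepAlt}
(see~\cite{robust} for much more on their normal subsets) and in bounded rank~\cite{skresanov},
but Sheinfeld~\cite[Theorem~8.2]{sheinfeld} recently gave counterexamples in special linear groups over \( \F_5 \).

We show that the obstruction in these examples is confined to a small explicit set of classes. For nearly all other classes a far smaller density is enough,
\emph{and the subset need not be normal}.

Throughout, a \emph{classical group} is a simple group \( G = \hG/Z(\hG) \), where \( \hG \) is one of
\( \mathrm{SL}_n(q) \), \( \mathrm{SU}_n(q) \), \( \mathrm{Sp}_n(q) \), \( \Omega^{\circ,\pm}_n(q) \), with \( nq \) odd or \( n \) even in the last case.
We write \( I \) for the corresponding full linear or isometry group. For \( x \in I \), let \( \rk x \) be the rank of \( x - 1 \) on the natural module.
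The \emph{support} \( t = \supp g \) of \( g \in G \) is the codimension of a largest eigenspace, over \( \overline{\F}_q \), of a preimage of \( g \) in \( \hG \).
When \( t < n/2 \), we call \( g \) \emph{twisted} if no preimage \( x \in \hG \) has \( \rk x = t \).
Twisted elements exist only if \( I \) contains a scalar matrix outside \( \hG \).
Finally, \( x \in \hG \) is \emph{balanced} if \( \rk x = 2k \) is even and, in the symplectic case with \( q \) odd, the Wall form of \( x \)
has discriminant \( (-1)^k \) (see Section~\ref{sPrelim}). In orthogonal groups every element of \( \hG \) is balanced.

Let \( m(G) \) denote the least index of a proper subgroup of \( G \). Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant \( c > 0 \) with the following property. Let \( G \) be a nonabelian finite simple group, let \( g \in G \),
and let \( A \subseteq G \) be any subset with \( |A| \geq |G|/m(G)^c \). Then \( A^{-1}A \cap g^G \neq \varnothing \), except possibly when \( G \) is classical and either
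\begin{enumerate}[\rm (a)]
\item \( g \) is twisted and \( \supp g < \sqrt n \), or
\item \( G \) is symplectic or unitary, and \( g \) has a preimage \( x \in \hG \) which is not balanced and has \( \rk x \leq 2 \).
\end{enumerate}
\end{theorem}

The density is best possible up to the value of \( c \), because a subgroup of index \( m(G) \) misses some class by Jordan's theorem.
Case~(a) is a true exception, and Theorem~\ref{two} below gives the correct density there. Case~(b) consists of transvections and,
for symplectic groups in odd characteristic, certain products of two transvections. We do not know whether it is a true exception;
as explained in Section~\ref{remarks}, removing it would solve a problem of Gowers and Alon on graphs.

In many families neither case occurs. For instance, every normal Cayley graph of \( \mathrm{SL}_n(2) \) with at least one edge has chromatic number at least \( 2^{c'n} \), where \( c' > 0 \) is absolute.
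We also see exactly which linear and orthogonal groups satisfy Pyber's conjecture when the field is fixed.

\begin{corollary}\label{pyber}
Let \( G \) be a linear or orthogonal classical group.
\begin{enumerate}[\rm (i)]
\item Suppose that \( \hG \) contains all scalar matrices of \( I \), that is, \( q-1 \) divides \( n \) in the linear case and \( -1 \in \hG \) in the orthogonal case.
If \( |A| \geq |G|/m(G)^c \), then \( A^{-1}A \) meets every class of \( G \). In particular, Pyber's question has a positive answer for these groups.
\item Otherwise, for \( n \) large, \( G \) has a normal subset \( A = A^{-1} \) with \( |A| \geq q^{-C}|G| \) and \( A^2 \neq G \), where \( C \) is an absolute constant.
\end{enumerate}
\end{corollary}

Our second result is the optimal form of ``Gowers' trick for two subsets''. The exponent \( t \) given by~\cite{skresanov, larsenTiep} becomes \( t^2 \),
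until it reaches the limit imposed by subgroups.

\begin{theorem}\label{two}
There are absolute constants \( c, C > 0 \) such that the following holds for every classical group \( G \) and every \( g \in G \) of support \( t \geq 1 \).
\begin{enumerate}[\rm (i)]
\item If \( A, B \subseteq G \) and \( |A| \cdot |B| \geq q^{-c\min\{t^2,\, n\}}|G|^2 \), then \( AB \cap g^G \neq \varnothing \).
\item If \( n \) is large and \( t \leq \sqrt n \), there are inverse-closed normal subsets \( A, B \) with \( |A| \geq q^{-Ct^2}|G| \), \( |B| \geq |G|/2 \)
and \( g \notin AB \). If \( g \) is twisted, then also \( g \notin A^2 \).
\end{enumerate}
\end{theorem}

The sets in~(ii) are a variant of those in~\cite{lst, sheinfeld}; the main content is~(i).

A theorem of Frankl and R\"odl~\cite{franklRodl} says that a binary code which omits one even distance, of size proportional to the length, has exponentially small density.
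Ellis, Kindler and Lifshitz~\cite{ekl} studied a related problem for linear maps, in which agreement on a subspace of a given small dimension is forbidden.
We prove an analogue in which only a single conjugacy class is forbidden.

\begin{theorem}\label{fr}
Let \( G \) be a classical group with \( n \) large, and let \( g \in G \) have a preimage \( x \in \hG \) with \( 1 \leq s = \rk x \leq n/200 \).
If \( G \) is symplectic or unitary, assume that \( x \) is balanced. If \( A^{-1}A \cap g^G = \varnothing \), then
\[ |A|/|G| \leq q^{-ns/100} \leq |g^G|^{-1/200}. \]
\end{theorem}

A greedy choice gives such a set of density at least \( 1/(2|g^G|+1) \). Thus the chromatic number of \( \Cay(G, g^G) \) lies between two fixed powers of its valency.

The bound \( R(g) \) forgets the signs of character values, and our results come from recovering them.
The main observation is that \emph{the character ratios at an element of small rank are determined, up to a tiny relative error, by its rank and its discriminant.}

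\begin{theorem}\label{mult}
Let \( n \) be large, let \( \chi \in \Irr(I) \) and \( \omega = \chi/\chi(1) \), and let \( r \in I \) be any element with \( \rk r = 1 \).
Suppose that \( g, g_1, \dots, g_k \in I \) satisfy
\[ s = \rk g = \sum_i \rk g_i \leq n/200, \qquad \disc g = \prod_i \disc g_i. \]
Then
\[ |\omega(g) - \omega(g_1) \cdots \omega(g_k)| \leq q^{-n/20} \max\{ |\omega(r)|,\, q^{-n/100} \}^s. \]
\end{theorem}

This is a finite version of the multiplicativity of characters of groups such as \( \mathrm{GL}_\infty(q) \), see~\cite{skudlarek},
and is close in spirit to the rank and level theories of Gurevich and Howe~\cite{gh} and Guralnick, Larsen and Tiep~\cite{glt}.
Our proof does not use those theories. It is elementary, and works for all types and characteristics at once.

In Section~\ref{sPrelim} we collect what we need about class operators and Wall forms. The theorems are proved in Section~\ref{sProofs},
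and Section~\ref{remarks} discusses the cases that remain.

\section{Preliminaries}\label{sPrelim}

All implied constants are absolute, and ``\( n \) large'' means that \( n \) exceeds an absolute constant. We use two results from the literature.

\begin{proposition}[{\cite[Corollary~1]{skresanov}}]\label{mix}
Let \( G \) be a finite group and \( 1 \neq g \in G \). If \( A, B \subseteq G \) are nonempty and \( |A| \cdot |B| \geq R(g)^2|G|^2 \), then \( AB \cap g^G \neq \varnothing \).
\end{proposition}

\begin{proposition}[\cite{larsenTiep}]\label{lt}
There is an absolute constant \( \sigma > 0 \) such that \( R(g) \leq q^{-\sigma} \) for every noncentral element \( g \) of a finite quasisimple group of Lie type over \( \F_q \).
If the group is classical, then \( R(g) \leq q^{-\sigma \supp g} \).
\end{proposition}

The second statement is~\cite[Theorem~A]{larsenTiep}, in its formulation by supports, combined with the Landazuri--Seitz bounds on character degrees.

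Let \( X \) be a finite group and \( X' \) its derived subgroup. We scale the counting measure on \( X \) so that \( X' \) has mass \( 1 \).
For \( g \in X \) define an operator on \( L^2(X) \) and a quantity
\[ (T_g f)(x) = \E_{y \in X} f(xg^y), \qquad e_g(A,B) = \langle 1_A, T_g 1_B \rangle. \]
Then \( e_g(A,B) > 0 \) if and only if \( A^{-1}B \) meets \( g^X \). The operators \( T_g \) commute, and \( T_g \) acts on the isotypic component of \( \chi \in \Irr(X) \)
by the scalar \( \chi(g)/\chi(1) \). The components of the linear characters span the functions that are constant on cosets of \( X' \).

The next lemma, a resampling argument of the kind used to count paths in graphs, replaces a product of three elements by a product of three independent conjugates.

\begin{lemma}\label{resample}
Suppose that each of \( A, B \subseteq X \) lies in a coset of \( X' \). If \( g_0 = g_1g_2g_3 \) and \( e = e_{g_0}(A,B) \), then
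\( \langle 1_A, T_{g_1}T_{g_2}T_{g_3}1_B \rangle \geq (e/3)^3 \).
\end{lemma}
\begin{proof}
Choose \( x_0 \) uniformly in the coset containing \( A \), choose \( y \in X \) uniformly and independently, and set \( x_i = x_{i-1}g_i^y \).
Then \( e = \Pr[x_0 \in A,\, x_3 \in B] \). Put \( a = T_{g_1^{-1}}1_A \) and \( b = T_{g_3}1_B \).
Each \( x_i \) is uniform in a coset and independent of \( y \), so
\[ \Pr[x_0 \in A \mid x_1] = a(x_1), \qquad \Pr[x_3 \in B \mid x_2] = b(x_2). \]
Hence each of the events \( \{ x_0 \in A,\, a(x_1) < e/3 \} \) and \( \{ x_3 \in B,\, b(x_2) < e/3 \} \) has probability at most \( e/3 \).
So with probability at least \( e/3 \), both \( a(x_1) \) and \( b(x_2) \) are at least \( e/3 \).
The inner product in the statement equals \( \langle a, T_{g_2}b \rangle = \E\, a(x_1)b(x_2) \).
\end{proof}

We now turn to classical groups with \( n \) large, so that \( I' = \hG \). Let \( K = \F_q \) in the symplectic and orthogonal cases,
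\( K = \F_{q^2} \) in the unitary case, and \( K = \F_q \times \F_q \) in the linear case. Let \( a \mapsto \bar a \) be, respectively, the identity, the automorphism of order two,
and the exchange of factors. Put \( \epsilon = -1 \) in the symplectic case and \( \epsilon = 1 \) otherwise.
Then \( I \) is the isometry group of \( V = K^n \) with a nondegenerate form \( (x,y) = \epsilon\overline{(y,x)} \), linear in \( y \),
or, in the orthogonal case, with a quadratic form \( Q \) polarizing to \( (x,y) \).
In the linear case a \( K \)-module is a pair of vector spaces, and \( V \) is the sum of the natural module and its dual.

We view a tuple \( u \in V^s \) as a map \( K^s \to V \), and define \( u^* : V \to K^s \) by \( (u^*x)_i = (u_i, x) \).
For matrices, \( * \) is the conjugate transpose. Say that \( u \) \emph{fits} \( W \in \mathrm{GL}_s(K) \) if \( u^*u = W + \epsilon W^* \)
and, in the orthogonal case, \( Q(u_i) = W_{ii} \) for all \( i \). Direct calculation shows that then
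\[ g(u,W) = 1 - uW^{-1}u^* \]
lies in \( I \), whether or not \( u \) is injective, and that
\begin{equation}\label{rules}
\begin{gathered}
g(u,W)^{-1} = g(u, \epsilon W^*), \\
g(u',W_1)\, g(u'',W_2) = g\left( (u',u''), \begin{pmatrix} W_1 & u'^*u'' \\ 0 & W_2 \end{pmatrix} \right).
\end{gathered}
\end{equation}
By Wall's parametrization~\cite{wall}, \cite[Chapter~11]{taylor}, every \( g \in I \) equals \( g(u,W) \) for an injective \( u \).
Here \( s = \rk g \), and the \emph{Wall matrix} \( W \) is unique up to congruence \( W \mapsto P^*WP \).
By Witt's lemma, \( W \) determines the conjugacy class of \( g \) in \( I \). The \emph{discriminant} \( \disc g \) is the class of \( \det W \) in \( K^\times/\{ a\bar a : a \in K^\times \} \).

We have \( \det g = (-\epsilon)^s\, \overline{\det W}/\det W \). In the orthogonal case \( \disc g \) is the spinor norm,
and \( \hG \) consists of the elements of even rank and trivial discriminant. We shall use the following consequences.
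\begin{itemize}
\item The rank and the discriminant determine the coset \( g\hG \). In the linear and unitary cases, the rank and the determinant determine the discriminant.
\item The balanced elements are the elements of \( I \) with rank \( 2k \) and discriminant \( \epsilon^k \) for some \( k \).
Also \( \disc g \cdot \disc g^{-1} = \epsilon^{\rk g} \).
\end{itemize}
Note too that if \( \rk g \leq n/200 \), then \( g \) centralizes the isometry group of a large nondegenerate subspace, so \( g^I = g^{\hG} \).

If the form \( x^*Wy \) is nondegenerate on a free submodule of rank \( s_1 \), then \( W \) is congruent to a block upper triangular matrix whose first block has size \( s_1 \).
Such a submodule of rank~\( 1 \) exists unless \( K = \F_q \) and \( W \) is alternating. (In the linear case, use that a vector space is not a union of two proper subspaces.)
It follows that there is one of rank \( 2 \) whenever \( s \geq 2 \), and hence one of every even rank up to \( s \).

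For a \( K \)-module \( P \), let \( \gamma(P) \) be the number of possibly degenerate forms on \( P \) of the same kind as the form on \( V \) (Hermitian, alternating or quadratic).
For \( W \in \mathrm{GL}_s(K) \) and \( u \in V^s \), put \( w_W(u) = \gamma(K^s) \) if \( u \) fits \( W \), and \( w_W(u) = 0 \) otherwise. Set \( \kappa = q^{-n/5} \).

\begin{lemma}\label{count}
Let \( s \leq n/100 \), let \( u \in V^s \) be uniformly random, and let \( N \) be a submodule of \( K^s \). Then
\[ \E[w_W(u) 1_{\ker u = 0}] = 1 + O(\kappa), \qquad \E[w_W(u) 1_{\ker u = N}] \leq 2|N|^{s-n}. \]
\end{lemma}
\begin{proof}
Let \( P = K^s/N \). We claim that each form on \( P \) is induced by \( (1+O(\kappa))|P|^n/\gamma(P) \) injective maps \( P \to V \).
If \( K \) is a field, choose the images of a basis one at a time. The \( k \)th vector must lie in a given affine subspace of codimension \( k-1 \),
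avoid the span of the earlier vectors and, except in the symplectic case, have a given norm in \( \F_q \).
The form has rank at least \( n-2k \) on the underlying linear subspace. So by the usual Gauss sum estimate the norm is equidistributed with relative error \( O(q^{1+k-n/2}) \),
and removing the span changes the count by less than that. Multiplying over \( k \) proves the claim.
In the linear case choose first the vectors and then the covectors; only linear conditions occur.

Finally, \( |P|^n = |V|^s|N|^{-n} \), and in each of the four cases \( \gamma(K^s)/\gamma(P) \leq |N|^s \).
\end{proof}

\section{Proofs of main results}\label{sProofs}

We prove the theorems in reverse order.
\medskip

\noindent\emph{Proof of Theorem~\ref{mult}.}
Let \( \ell \) be the largest multiple of \( 4 \) not exceeding \( n/100 \). Let \( \theta \in [q^{-n/100}, 1] \) be the least number in this interval such that
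\( |\omega(h)| \leq \theta^{\rk h} \) for all \( h \in I \) with \( \rk h \leq \ell \).
If \( h \) has Wall matrix \( W \) of size \( s \leq \ell \), put
\[ \nu(h) = \nu(W) = \omega(h)/\theta^s, \qquad \text{so that } |\nu| \leq 1. \]

\emph{Step 1: non-injective tuples.}
If \( u \) fits \( W \) and has kernel \( N \), then \( s - 2\log_q|N| \leq \rk g(u,W) \leq s \), and so \( |\omega(g(u,W))| \leq \theta^s|N|^{n/50} \).
The module \( K^s \) has at most \( q^{\delta(s+1)} \leq q^{\delta n/50} \) submodules of order \( q^\delta \). Lemma~\ref{count} now gives, for \( \delta \geq 1 \),
\begin{equation}\label{degenerate}
\E\big[ w_W(u)\, |\omega(g(u,W))|\, 1_{|\ker u| \geq q^\delta} \big] \leq 4\theta^s q^{-0.95\delta n}.
\end{equation}
In particular,
\begin{equation}\label{phi}
\Phi(W) := \E\big[ w_W(u)\, \omega(g(u,W)) \big] = \theta^s(\nu(W) + O(\kappa)).
\end{equation}

\emph{Step 2: splitting.} We claim that if \( W_1, W_2 \) have sizes \( s_1, s_2 \leq \ell/2 \), then for every \( M \),
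\begin{equation}\label{split}
\nu(W) = \nu(W_1)\nu(W_2) + O(\kappa), \qquad \text{where } W = \begin{pmatrix} W_1 & M \\ 0 & W_2 \end{pmatrix}.
\end{equation}
Let \( \rho \) be a unitary representation affording \( \chi \). Let \( \tau \) be the normalized trace, and give operators the norm \( \|x\| = \tau(xx^*)^{1/2} \). Put
\[ a(u') = w_{W_1}(u')\rho(g(u',W_1)), \qquad b(u'') = w_{W_2}(u'')\rho(g(u'',W_2)). \]
Fix an additive character \( \psi \) of \( K \) that is nontrivial on every nonzero ideal.
The tuple \( (u',u'') \) fits \( W \) exactly when \( u' \) fits \( W_1 \), \( u'' \) fits \( W_2 \) and \( u'^*u'' = M \).
Moreover \( \gamma(K^{s_1+s_2}) = \gamma(K^{s_1})\gamma(K^{s_2})|K|^{s_1s_2} \). Expanding the last condition in characters and using~\eqref{rules}, we get
\[ \Phi(W) = \sum_\Lambda \psi(-\tr \Lambda^*M)\, S_\Lambda, \qquad S_\Lambda = \E\big[ \psi(\tr \Lambda^*u'^*u'')\, \tau(a(u')b(u'')) \big], \]
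where \( \Lambda \) ranges over \( s_1 \times s_2 \) matrices. By Schur's lemma \( \E a \) and \( \E b \) are scalars, so \( S_0 = \Phi(W_1)\Phi(W_2) \).

Let \( \Lambda \neq 0 \), and let its image have order \( q^\delta \); the image of \( \Lambda^* \) has the same order.
The factor \( \psi(\tr \Lambda^*u'^*u'') \) depends only on \( u'\Lambda \) and \( u''\Lambda^* \), and is a perfect pairing between two groups of order \( q^{\delta n} \).
So we may replace \( a \) and \( b \) by their conditional expectations \( \bar a \) and \( \bar b \) given \( u'\Lambda \) and \( u''\Lambda^* \).
The matrix of a perfect pairing is \( q^{\delta n/2} \) times a unitary matrix, whence (this is Lindsey's lemma)
\[ |S_\Lambda| \leq q^{-\delta n/2}\, (\E\|\bar a\|^2)^{1/2} (\E\|\bar b\|^2)^{1/2}. \]
For independent uniform \( u, v \in V^{s_1} \) we have
\[ \E\|\bar a\|^2 = q^{\delta n}\, \E\big[ 1_{u\Lambda = v\Lambda}\, w_{W_1}(u)w_{W_1}(v)\, \omega(g(u,W_1)^{-1}g(v,W_1)) \big]. \]
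For an \( s_1 \times s_1 \) matrix \( M' \), let \( W' = \left(\begin{smallmatrix} \epsilon W_1^* & M' \\ 0 & W_1 \end{smallmatrix}\right) \).
Then \( w_{W_1}(u)w_{W_1}(v) \) is the average of \( w_{W'}(u,v) \) over \( M' \). If \( (u,v) \) fits \( W' \), the argument of \( \omega \) above is \( g((u,v),W') \), by~\eqref{rules}.
The condition \( u\Lambda = v\Lambda \) forces \( |\ker(u,v)| \geq q^\delta \). As \( 2s_1 \leq \ell \), inequality~\eqref{degenerate} applies and gives
\( \E\|\bar a\|^2 \leq 4\theta^{2s_1}q^{0.05\delta n} \). The same holds for \( \bar b \), and therefore
\[ |S_\Lambda| \leq 4\theta^{s_1+s_2}q^{-0.45\delta n}. \]
Choosing first the image and then the columns, we see that at most \( q^{0.03\delta n} \) matrices \( \Lambda \) have image of order \( q^\delta \).
So \( \sum_{\Lambda \neq 0}|S_\Lambda| = O(\kappa\theta^{s_1+s_2}) \), and~\eqref{split} follows from~\eqref{phi}.

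\emph{Step 3: relations.}
Every invertible matrix of size \( s \) with \( 3 \leq s \leq \ell \) is congruent to one as in~\eqref{split}, since \( \ell/2 \) is even.
So is every non-alternating one of size \( 2 \). Hence \( \nu(W) \) is, up to \( O(n\kappa) \), a product of factors \( \nu(a) \) with \( a \in K^\times \)
and, if \( K = \F_q \), of factors \( \nu(J) \) with \( J = \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right) \).
The determinants of these blocks multiply to \( \det W \) modulo norms, and \( \nu(a) \) depends only on \( a \) modulo norms.

Let \( z \) be the value of \( \nu \) at the \( 1 \times 1 \) matrix \( (1) \).
The form with matrix \( \left(\begin{smallmatrix} a & 1-a-b \\ 0 & b \end{smallmatrix}\right) \) takes the value \( 1 \) at \( e_1+e_2 \).
It is therefore congruent to a triangular one with diagonal \( (1, ab) \), and~\eqref{split} gives
\begin{equation}\label{letters}
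\nu(a)\nu(b) = z\,\nu(ab) + O(\kappa).
\end{equation}

Let \( K = \F_q \). The form \( J \oplus (1) \) takes the value \( 1 \) at \( e_1+e_3 \).
The complement \( \{ y : y^*(J \oplus (1))(e_1+e_3) = 0 \} \) contains \( e_2+e_3 \), so it is not alternating.
Thus \( J \oplus (1) \) is congruent to a triangular matrix, and \( z\nu(J) = z^3 + O(\kappa) \).
Next, \( \left(\begin{smallmatrix} J & M \\ 0 & J \end{smallmatrix}\right) \) with \( M \neq 0 \) is not alternating, and neither is any invertible matrix of size \( 3 \).
So this matrix splits into two blocks of size \( 1 \) and one of size \( 2 \). Whether or not the last block is alternating,
the relations already proved give \( \nu(J)^2 = z^4 + O(\kappa) \). Consequently \( (\nu(J) - z^2)^2 = O(\kappa) \).

We conclude that for every \( W \) of size \( s \), \( 1 \leq s \leq \ell \),
\begin{equation}\label{formula}
\nu(W) = z^{s-1}\nu(\det W) + O(n\kappa^{1/2}).
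\end{equation}

\emph{Step 4: conclusion.}
By~\eqref{formula} and~\eqref{letters}, the elements in the theorem satisfy
\[ \nu(g) - \nu(g_1)\cdots\nu(g_k) = O(n^2\kappa^{1/2}). \]
For large \( n \) this is at most \( q^{-n/20}/2 \) in absolute value. It remains to show that \( \theta^s \leq 2\max\{ |\omega(r)|, q^{-n/100} \}^s \),
and we may assume that \( \theta > q^{-n/100} \). By the minimality of \( \theta \), some \( h \neq 1 \) has \( |\nu(h)| = 1 \).
By~\eqref{rules} and~\eqref{letters}, for all \( a \in K^\times \),
\[ |\nu(a)|^2 = \nu(a)\nu(\epsilon\bar a) = z\nu(\epsilon) + O(\kappa) = |z|^2 + O(\kappa). \]
So~\eqref{formula} applied to \( h \) gives \( |z| \geq 1 - O(n\kappa^{1/2}) \), and then \( |\nu(r)|^s \geq 1/2 \), as required.
\qed
\medskip

From now on, for a classical group we take \( X = I \), and we replace subsets of \( G \) by their full preimages in \( \hG \).
The densities of \( A \) and \( B \) are denoted by \( \alpha \) and \( \beta \). Under the hypotheses of Theorem~\ref{mult} we have the operator norm bound
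\begin{equation}\label{operator}
\| T_g - T_{g_1} \cdots T_{g_k} \| \leq q^{-n/20}.
\end{equation}

\noindent\emph{Proof of Theorem~\ref{fr}.}
We first show that \( \operatorname{Re}\omega(x) \geq -q^{-ns/100} \) for all \( \chi \in \Irr(I) \).
If \( x \) is balanced, apply Theorem~\ref{mult} to \( x \) and the list \( r, r^{-1}, \dots, r, r^{-1} \) of length \( s \).
The product of the ratios is \( |\omega(r)|^s \). If \( |\omega(r)| \geq q^{-n/100} \), the error is smaller than this product.
Otherwise the error is at most \( q^{-ns/100} \). Either way the claim holds.

In the linear case, use \( s \) copies of a transvection \( r \) instead. The transvections with a given centre, together with the identity, form a subgroup of order \( q^{n-1} \).
Hence \( \omega(r) \) is real and at least \( -1/(q^{n-1}-1) \). If \( |\omega(r)| \geq q^{-n/100} \), then \( \omega(r) > 0 \), and \( \operatorname{Re}\omega(x) > 0 \) as before.
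Otherwise \( \operatorname{Re}\omega(x) \geq -q^{-(n-2)s} - q^{-n/20-ns/100} \), which is enough.

We finish as in Hoffman's bound. The function \( 1_A \) has squared norm \( \alpha \).
Its projection to the components of the linear characters has squared norm \( \alpha^2 \), and \( T_x \) is the identity there. So for every \( A \subseteq \hG \),
\begin{equation}\label{hoffman}
e_x(A,A) \geq \alpha^2 - q^{-ns/100}\alpha.
\end{equation}
This gives the first inequality of the theorem. The second holds because \( |g^G| \leq |V|^s \leq q^{2ns} \).
\qed
\medskip

For each \( j \leq n/400 \), fix a balanced element \( h_j \) of rank \( 2j \). The proof of Theorem~\ref{two} rests on the fact that the spectrum of \( T_{h_1} \) is sparse.

\begin{lemma}\label{sparse}
Let \( n \) be large and let \( \chi \in \Irr(I) \) be nonlinear. Then \( \omega(h_1) = q^{-i} + O(q^{-n/40}) \) for some integer \( i \geq 1 \).
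\end{lemma}
\begin{proof}
Let \( m = \lfloor n/5 \rfloor \), and choose \( e, f \in V^m \) which together form a basis of a totally singular free submodule. The map
\[ Y \mapsto \phi(Y) = 1 - eYf^* + \epsilon fY^*e^* \]
is a homomorphism from the additive group of \( m \times m \) matrices over \( K \) to \( I \).
Restricting \( \chi \) to its image, we obtain a random matrix \( Z \) such that \( \omega(\phi(Y)) = \E\,\psi(\tr Z^*Y) \) for all \( Y \).
Put \( \zeta = |Z^*K^m|^{-1} \), a random variable with values in \( \{ 1, q^{-1}, q^{-2}, \dots \} \).

Let \( j \in \{1,2\} \), and let \( a, b \) be independent uniform \( m \times j \) matrices. Then \( \E\,\omega(\phi(ab^*)) = \Pr[Z^*a = 0] = \E\zeta^j \).
With probability \( 1 - O(q^{1-m}) \) both \( a \) and \( b \) are injective, and then \( \phi(ab^*) \) is balanced of rank \( 2j \).
Theorem~\ref{mult} gives \( \E\zeta^j = \omega(h_1)^j + O(q^{-n/20}) \).
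So \( \zeta \) has variance \( O(q^{-n/20}) \), and one of its values \( q^{-i} \) is within \( O(q^{-n/40}) \) of \( \omega(h_1) \).
Since \( \chi|_{\hG} \) has no trivial constituent, \( |\omega(h_1)| \leq 2^{-\sigma} \) by Proposition~\ref{lt}. Hence \( i \neq 0 \).
\end{proof}

\noindent\emph{Proof of Theorem~\ref{two}.}
(i) If \( n \) is bounded, or \( t \) is bounded, or \( t > n/200 \), then \( \min\{t^2, n\} = O(t) \), and Propositions~\ref{mix} and~\ref{lt} apply.
So assume that \( t \) and \( n \) are large, that \( t \leq n/200 \), and that \( c \leq 1/100 \). Replacing \( A \) by \( A^{-1} \), we must show that \( A^{-1}B \) meets \( g^G \).

Put \( k = \lfloor (t-1)/2 \rfloor \). We first prove that for all \( B' \subseteq \hG \) of density \( \beta \),
\begin{equation}\label{target}
e_{h_k}(A,B') \geq (\alpha\beta/54)^3 - q^{-n/20}.
\end{equation}
We use the standard polynomial method for bounding the distance between two sets of vertices in a graph, as in~\cite{cgy}. Let
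\[ p(y) = \prod_{i=1}^k \frac{y - q^{-i}}{1 - q^{-i}} = \sum_{j=0}^k c_jy^j. \]
Then \( p(1) = 1 \), \( \sum_j |c_j| \leq 9 \), and \( |p(q^{-i})| \leq 4q^{-k^2/2} \) for every \( i \geq 1 \).
By Lemma~\ref{sparse}, the operator \( p(T_{h_1}) \) has norm at most \( 4q^{-k^2/2} + O(nq^{-n/40}) \) on the components of the nonlinear characters.
It is the identity on the other components. By~\eqref{operator} we may replace \( T_{h_1}^j \) by \( T_{h_j} \), and we obtain
\[ \sum_{j=0}^k c_j\, e_{h_j}(A,B') \geq \alpha\beta - 4q^{-k^2/2} - O(nq^{-n/40}) \geq \alpha\beta/2. \]
So \( e_{h_j}(A,B') \geq \alpha\beta/18 \) for some \( j \leq k \).
Take \( h \in I \) of rank \( k-j \), and apply Lemma~\ref{resample} to the factorization \( h_j = h_j \cdot h \cdot h^{-1} \).
By~\eqref{operator}, \( T_{h_j}T_hT_{h^{-1}} \) is within \( q^{-n/20} \) of \( T_{h_k} \), and~\eqref{target} follows.

A preimage of \( g \) has the form \( \lambda x \), where \( \lambda \in I \) is a scalar matrix and \( \rk x = t \).
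Choose \( y \in I \) of rank \( t - 2k \in \{1,2\} \) with \( \disc y = \epsilon^k \disc x \).
Then \( y\hG = x\hG = \lambda^{-1}\hG \), and \( T_x \) is within \( q^{-n/20} \) of \( T_{h_k}T_y \). Therefore
\[ e_{\lambda x}(A,B) = e_x(A, B\lambda^{-1}) \geq \E_{y' \in y^I}\, e_{h_k}(A, B\lambda^{-1}y'^{-1}) - q^{-n/20}. \]
Each set \( B\lambda^{-1}y'^{-1} \) lies in \( \hG \). Since \( \alpha\beta \geq q^{-n/100} \), inequality~\eqref{target} shows that the right side is positive.
As \( x^I = x^{\hG} \), part~(i) follows.

(ii) Let \( \F \) be the field of the natural module, and put \( d_\mu(x) = \dim\ker(x-\mu) \) for \( \mu \in \F^\times \). Define
\begin{align*}
B_0 &= \{ x \in \hG : d_\mu(x) \leq 2 \text{ for all } \mu \}, \\
A_0 &= \{ x \in \hG : d_1(x) \geq t+3 \text{ and } d_\mu(x) \leq 2 \text{ for all } \mu \neq 1 \}.
\end{align*}
Both sets are normal and inverse-closed. Let \( A \) and \( B \) be their images in \( G \).
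Every preimage \( \hat g \) of a conjugate of \( g \) has an eigenspace of codimension \( t \), say for the eigenvalue \( \lambda \).
So \( d_\lambda(x\hat g) \geq 3 \) for \( x \in A_0 \). Thus \( x\hat g \notin B_0 \), and if \( g \) is twisted, then \( \lambda \neq 1 \) and \( x\hat g \notin A_0 \).
It remains to estimate the densities.

The average of \( |\F|^{d_\mu(x)} \) over \( \hG \) is at most the number of orbits on vectors, which is at most \( |\F|+1 \).
By Markov's inequality \( B_0 \) has density at least \( 1 - (|\F|^2-1)/|\F|^3 \geq 1/2 \).

Let \( k \in \{t+3, t+4\} \) be even, and let \( U \) run over the nondegenerate free submodules of \( V \) of rank \( k \) and of one isometry type.
Consider the pairs \( (U,x) \) in which \( x \) is trivial on \( U \) and acts on \( U^\perp \) as an element of the analogue of \( B_0 \).
Each such \( x \) lies in \( A_0 \). By Witt's lemma there are at least \( |\hG|/(2|I(U)|) \geq |\hG|/(2|K|^{k^2}) \) pairs, where \( I(U) \) is the isometry group of \( U \).
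Each \( x \) occurs in at most \( |K|^{2(k+2)} \) of them, because \( d_1(x) \leq k+2 \). Hence \( A_0 \) has density at least \( q^{-Ct^2} \).
\qed
\medskip

\noindent\emph{Proof of Theorem~\ref{main}.}
We use the classification of finite simple groups, and may assume that \( g \neq 1 \). If \( \alpha > 1/2 \), then \( A^{-1}A = G \),
so by decreasing \( c \) we can discard finitely many groups. For groups of Lie type of bounded rank we have \( m(G) \leq q^{O(1)} \),
and Propositions~\ref{mix} and~\ref{lt} apply. Write \( e_x = e_x(A,A) \).

\emph{Classical groups of large dimension.} Here \( m(G) \leq q^{2n} \), so \( \alpha \geq q^{-2cn} \).
If \( t = \supp g \geq \sqrt n \), apply Theorem~\ref{two}. Otherwise, as we are not in case~(a), \( g \) has a preimage \( x \in \hG \) with \( \rk x = t < \sqrt n \).
If \( G \) is linear or \( x \) is balanced, then \( e_x \geq \alpha^2/2 \) by~\eqref{hoffman}.
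As we are not in case~(b), we are left with symplectic and unitary groups and \( t \geq 3 \).

Suppose that \( t \) is odd. Let \( v, w \) span a totally isotropic plane inside a nondegenerate subspace \( U \) of dimension \( 4 \),
and let \( a \in K^\times \) satisfy \( a + \epsilon\bar a = 0 \). Then
\[ g(v+w, a)\, g(v,-a)\, g(w,-a) = 1 - a^{-1}(vw^* + wv^*). \]
The three factors are transvections. The product has rank \( 2 \) and discriminant \( -a^2 \), so it is balanced.
Let \( h \) be a balanced element of rank \( t-3 \) acting trivially on \( U \), and put
\[ g_1 = g(v+w,a), \qquad g_2 = g(v,-a), \qquad g_3 = g(w,-a)h. \]
Their ranks add up to \( t \). Their discriminants multiply to \( \disc x \): this is automatic in the unitary case, since all determinants are \( 1 \),
and in the symplectic case we arrange it by the choice of \( a \). The product \( g_1g_2g_3 \) is balanced of rank \( t-1 \).
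By~\eqref{hoffman}, Lemma~\ref{resample} and~\eqref{operator},
\[ e_x \geq (\alpha^2/6)^3 - q^{-n/20} \geq \alpha^6/300. \]

Suppose that \( t \geq 4 \) is even and \( x \) is not balanced. Then \( G \) is symplectic and \( q \) is odd.
Let \( g_1 = g_2 \) be a transvection of a nondegenerate plane, and let \( g_3 \) act trivially on that plane and have rank \( t-2 \) and discriminant \( \disc x \).
Since \( g_1^2 \) is a transvection, \( g_1g_2g_3 \) has odd rank \( t-1 \geq 3 \).
The previous paragraph, Lemma~\ref{resample} and~\eqref{operator} give \( e_x \geq (\alpha^6/900)^3 - q^{-n/20} > 0 \).

\emph{Alternating groups.} Let \( G = \mathrm{Alt}(n) \), so that \( \alpha \geq n^{-c} \), and let \( g \) move \( s \) points.
Suppose that \( s > n^{1/4} \), and let \( H \) be the alternating group on these points.
Larsen and Shalev~\cite{larsenShalev} proved that \( |\chi(g)| \leq \chi(1)^{1/2+o(1)} \) for all irreducible characters of \( \mathrm{Sym}(s) \) when \( g \) has no fixed points.
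If \( \chi \) splits on \( H \), the values of its two halves differ from \( \chi(g)/2 \) by at most \( s^{\sqrt s} \), while \( \chi(1) \) is exponential in \( s \).
Hence \( R(g) \leq s^{-1/3} \) in \( H \). For some \( y \in G \), the set \( A_1 = y^{-1}A \cap H \) has density at least \( \alpha \) in \( H \).
By Proposition~\ref{mix}, \( A_1^{-1}A_1 \subseteq A^{-1}A \) meets \( g^H \).

Now let \( s \leq n^{1/4} \) and take \( X = \mathrm{Sym}(n) \); then \( g^X = g^G \).
Assume first that all nontrivial cycles of \( g \) have odd lengths \( 2k_i+1 \). Choose distinct points \( p_i \) at random.
Then choose independent random permutations \( a, a' \), each a product of disjoint cycles of lengths \( k_i+1 \), the \( i \)th passing through \( p_i \).
With probability \( 1 - O(n^{-1/2}) \) their supports share only the points \( p_i \), and conditionally on this \( a^{-1}a' \) is uniform in \( g^G \).
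Let \( y \) be a uniform permutation of the same sign as \( a \). Given \( y \) and the \( p_i \), the events \( ya \in A \) and \( ya' \in A \) are independent and equally likely.
By the Cauchy--Schwarz inequality both hold with probability at least \( \alpha^2 \). Thus \( e_g \geq \alpha^2 - O(n^{-1/2}) \geq \alpha^2/2 \).

In general write \( g = g_1g_2g_3 \) with disjoint supports, where \( g_3 \) consists of the cycles of odd length,
and each of \( g_1, g_2 \) contains half of the cycles of even length. Independent conjugates of the \( g_i \) have disjoint supports with probability \( 1 - O(n^{-1/2}) \), so
\[ \| T_g - T_{g_1}T_{g_2}T_{g_3} \| = O(n^{-1/2}). \]
Two cycles of even length with exactly one common point multiply to a cycle of odd length.
So some product of conjugates of \( g_1, g_2, g_3 \) has only cycles of odd length and moves at most \( s \) points.
Lemma~\ref{resample} gives \( e_g \geq (\alpha^2/6)^3 - O(n^{-1/2}) > 0 \).
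\qed
\medskip

\noindent\emph{Proof of Corollary~\ref{pyber}.}
In~(i) there are no twisted elements, so Theorem~\ref{main} has no exceptions. Also \( \log_2|G| \leq m(G)^c \) for all but finitely many classical groups.
In~(ii), let \( \lambda \in I \setminus \hG \) be a scalar matrix. The coset \( \lambda^{-1}\hG \) contains an element \( x \) of rank \( 1 \) or \( 2 \).
The image of \( \lambda x \) in \( G \) is twisted, and Theorem~\ref{two}(ii) applies.
\qed

\section{Final remarks}\label{remarks}

The hypothesis in Theorem~\ref{fr} that \( x \) is balanced cannot simply be dropped. For \( q \) even, \( \Omega_n^+(q) \) is a subgroup of \( \mathrm{Sp}_n(q) \)
of index at most \( 2q^n \), and all its elements have even rank. So for classes of odd rank in these groups, the density \( q^{-cn} \) of Theorem~\ref{main}
is optimal up to the value of \( c \). We have not determined the independence numbers of \( \Cay(G, g^G) \) for the remaining unbalanced classes, or for classes of rank close to \( n \).

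We finally explain why case~(b) of Theorem~\ref{main} is likely to need a different idea. A positive proportion of the elements of \( \mathrm{Sp}_n(2) \) fix no nonzero vector.
For such an element \( x \), let \( W_x \) be its Wall matrix in a fixed basis of \( V \). For any two of them, \( W_x - W_y \) is symmetric and has rank \( \rk(x^{-1}y) \).
Now identify symmetric \( n \times n \) matrices over \( \F_2 \) with graphs on \( \{0, 1, \dots, n\} \), the \( i \)th diagonal entry recording the edge \( \{0,i\} \).
Then every matrix of rank one is a clique.

Suppose that a family of graphs of density \( \alpha \) contains no two members whose symmetric difference is a clique.
Pulling back a suitable translate of it under \( x \mapsto W_x \), we get a subset \( A \subseteq \mathrm{Sp}_n(2) \) of density at least a constant times \( \alpha \)
such that \( A^{-1}A \) contains no transvection. So even an \( o(1) \) bound in case~(b) would show that such families of graphs have density tending to zero.
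This question was raised by Gowers in connection with the polynomial density Hales--Jewett conjecture, and was studied by Alon~\cite{alon}. We are not aware of a solution.

\end{document}
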